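\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\DD{\mathcal D}
\def\NN{\mathcal N}
\def\EE{\mathcal E}
\def\cA{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\pv}{\mathrm{p.v.}\!}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}

\title[Free boundary regularity with fractional pressure]{Free boundary regularity for the 1D porous medium equation with fractional pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the one dimensional porous medium equation with pressure $(-\Delta)^{-s}\rho$, for every $0<s<1$. We prove that any compactly supported solution, even one that starts from a measure, has a $C^\infty$ free boundary after a time controlled by its mass and initial diameter. From then on the support is an interval, the density is a smooth positive multiple of the distance to the boundary raised to the power $1-s$, and the Barenblatt profile is approached in every $C^k$ norm at the optimal rate. For nondegenerate data the smoothing is instantaneous. The proofs regard the Lagrangian map as the solution of a quasilinear nonlocal equation with finite slope, and control its derivatives by nonlinear lower bounds that hold up to the free boundary. We also obtain a sharp Aronson--B\'enilan estimate.
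\end{abstract}

\subjclass[2020]{35R35, 35R11, 35K65, 76S05}
\keywords{porous medium, fractional pressure, free boundary, nonlinear maximum principle}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Our subject is the nonlocal conservation law
\begin{equation}\label{eq:rho}
\partial_t\rho+\partial_x(\rho u)=0,\qquad u=\Psi*\rho,\qquad \Psi(z)=\frac{\sgn z}{\al|z|^{\al}},
\end{equation}
for a density $\rho(x,t)\ge0$ on $\RR$. Here $0<\al<2$ and the convolution is a principal value. Up to a positive constant, $u=-\partial_x(-\Delta)^{-s}\rho$ with $s=1-\al/2$. The function
\[
\mu(y)=\frac{\sin(\pi\al/2)}{\pi}\,(1-y^2)_+^{\al/2}
\]
satisfies Getoor's identity \cite{Ge}, which after one integration reads
\begin{equation}\label{eq:getoor}
\Psi*\mu(y)=y\qquad\text{for }|y|\le1.
\end{equation}
It generates the Barenblatt solution $R(t)^{-1}\mu(x/R(t))$, where $R(t)=((1+\al)t)^{1/(1+\al)}$.

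\subsection{Physical origins of the problem}
Caffarelli and V\'azquez \cite{CV11} proposed \eqref{eq:rho}, in any dimension, for a gas in a porous medium that obeys Darcy's law with a long range pressure. After a normalization, the limit $\al\to2$ is the classical equation $\partial_t\rho=\partial_x(\rho\,\partial_x\rho)$. In one dimension \eqref{eq:rho} is also the mean field equation for overdamped particles with Riesz repulsion, and it describes the spreading of parallel dislocations \cite{BKM}. It governs as well an invariant class of solutions of the singular Euler alignment system \cite{DKRT}. Although the interaction is nonlocal, compactly supported solutions stay compactly supported. Thus there is a free boundary between gas and vacuum.

\subsection{Summary of known results}
Weak solutions and finite speed of propagation were obtained in \cite{CV11}. Explicit self-similar solutions appear in \cite{BKM,BIK}, and \cite{BKM} develops a theory of viscosity solutions in one dimension. The equation is a Wasserstein gradient flow \cite{CFP,LMS}. Solutions are bounded and H\"older continuous \cite{CSV,CV16}, and in one dimension they converge to the Barenblatt profile with an explicit rate in entropy and transport distance \cite{CHSV}.

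These results do not describe the free boundary, whose regularity is among the open problems raised in \cite{Va}. To our knowledge it has been understood only for $\al=1$. In that case \eqref{eq:rho} reduces to the complex Burgers equation and is solved by free convolution with the semicircle law \cite{Bi}.

Much more is known for the classical porous medium equation. In one dimension the theory rests on the Aronson--B\'enilan estimate \cite{AB}, and the interface is eventually smooth \cite{AV}, indeed analytic \cite{An}. For higher dimensions see \cite{DH,Ko,KKV}.

\subsection{Main results}
We establish the one dimensional theory for all $\al\in(0,2)$. Since $\lambda\rho(x,\lambda t)$ solves \eqref{eq:rho} whenever $\rho$ does, we always normalize the mass to be $\int\mu$. Let $X(\cdot,t)$ be the nondecreasing function on $(-1,1)$ that pushes $\mu(y)\,dy$ forward to $\rho(t)$. Then \eqref{eq:rho} becomes
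\begin{equation}\label{eq:X}
\partial_tX(y,t)=\NN[X](y,t):=\pv\int_{-1}^1\Psi\big(X(y,t)-X(\eta,t)\big)\mu(\eta)\,d\eta .
\end{equation}
This is the gradient flow in $L^2(\mu)$ of
\[
\EE[X]=\frac12\iint W\big(X(y)-X(\eta)\big)\mu(y)\mu(\eta)\,dy\,d\eta .
\]
Here $W(z)=|z|^{1-\al}/(\al(\al-1))$ if $\al\ne1$, $W(z)=-\log|z|$ if $\al=1$, and we set $\EE[X]=+\infty$ unless $X$ is nondecreasing. The functional $\EE$ is convex and lower semicontinuous, and its domain is dense in the nondecreasing functions. By \cite[Chapter III]{Br}, it generates a semigroup of $L^2(\mu)$ contractions on these functions, and every $C^1$ curve with $-\partial_tX\in\partial\EE[X]$ is a trajectory of the semigroup. By \emph{the solution} we mean this trajectory, which is the Wasserstein gradient flow. It exists and is unique for every initial measure $\rho_0$ with finite second moment.

We call the solution \emph{regular} on $(t_0,\infty)$ if $X\in C^\infty([-1,1]\times(t_0,\infty))$, $\partial_yX>0$, and \eqref{eq:X} holds pointwise. Since $\rho(X(y,t),t)=\mu(y)/\partial_yX(y,t)$, a regular solution has the form
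\begin{equation}\label{eq:form}
\rho(x,t)=f(x,t)\,\big[(x-\xi_-(t))(\xi_+(t)-x)\big]_+^{\al/2},\qquad \xi_\pm(t)=X(\pm1,t).
\end{equation}
The free boundaries $\xi_\pm$ are $C^\infty$ and obey Darcy's law $\dot\xi_\pm=u(\xi_\pm,t)$. The factor $f$ is positive and $C^\infty$ on $\{\xi_-(t)\le x\le\xi_+(t),\ t>t_0\}$, boundary included.

\begin{theorem}[\bf Eventual regularity of the free boundary]\label{thm:eventual}
For each $\al\in(0,2)$ there is a constant $C_\al$ with the following property. Let $\rho_0$ be any nonnegative measure of mass $\int\mu$ supported in an interval of length $L>0$, and set $T=C_\al L^{1+\al}$. Then:
\begin{itemize}
\item[(i)] the solution is regular on $(T,\infty)$, and in particular \eqref{eq:form} holds;
\item[(ii)] for every $k\ge0$ and $t\ge2T$,
\[
\left\|\frac{\partial_yX(\cdot,t)}{R(t)}-1\right\|_{C^k[-1,1]}\le C_{\al,k}\,\frac Tt .
\]
\end{itemize}
\end{theorem}

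A time shift of the Barenblatt solution shows that the rate in (ii) is optimal. Some waiting time is to be expected. For $\al=1$, two atoms spread into two intervals, and the density has a cusp at the moment these merge \cite{Bi}. No waiting is needed when the initial map has finite slope.

\begin{theorem}[\bf Finite slope implies regularity]\label{thm:slope}
If $X_0$ is Lipschitz, then the solution is regular on $(0,\infty)$. If moreover $B^{-1}\le X_0'\le B$, then for $k\ge2$ and $0<t\le1$,
\begin{equation}\label{eq:smoothing}
\|\partial_y^kX(t)\|_{L^\infty}\le C(\al,k,B,t)\,\osc X_0' .
\end{equation}
\end{theorem}

Neither smallness nor continuity of $X_0'$ is assumed. The theorem applies, for example, when $\rho_0$ is supported on an interval and is bounded below there. It also applies when $\rho_0$ is comparable there to a power $a\in(-1,\al/2]$ of the distance to the endpoints. Our last result holds for all data.

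\begin{theorem}[\bf Aronson--B\'enilan estimate]\label{thm:AB}
For every solution, all $0<t_1<t_2$, and almost all $y>\eta$,
\[
y-\eta\le\frac{X(y,t_2)-X(\eta,t_2)}{R(t_2)}\le\frac{X(y,t_1)-X(\eta,t_1)}{R(t_1)} .
\]
\end{theorem}

For regular solutions the second inequality says that $\partial_xu\le1/((1+\al)t)$ on the support. This is a one-sided bound on the Laplacian of the pressure. Both inequalities are equalities for the Barenblatt solution.

The main tool comes from the work of Constantin, Gancedo, Shvydkoy and Vicol \cite{CGSV} on the Muskat equation, which builds on \cite{CoV,CTV}. They show that a modulus of continuity for the slope strengthens the nonlinear lower bound on the dissipation of the curvature. They then absorb the nonlinear terms by estimating Taylor remainders with that same dissipation. We find that, because of \eqref{eq:getoor}, equation \eqref{eq:X} has a similar structure in the difference quotients of $X$. Two further points are needed here. The kernel degenerates at the free boundary, and the bounds must be uniform there. Also, boundedness and continuity of the slope are hypotheses in \cite{CGSV}, whereas we have to prove them.

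Several other ideas are borrowed. Lagrangian coordinates based on the Barenblatt profile are standard for the classical equation \cite{An,Ko}. Our H\"older estimate doubles the variables as in \cite{IL}, with a small exponent as in \cite{CTV}. Two-point barriers that start with a jump at the origin were used for eventual regularization by Kiselev \cite{Ki} and Cameron \cite{Ca}. Our argument is one dimensional, and it does not address the problem in higher dimensions.

\section{Preliminaries}\label{sec:prelim}
In Sections \ref{sec:prelim}--\ref{sec:nonlinear}, $X\in C^\infty[-1,1]$ has positive slope $J=\partial_yX$. For $y,\eta\in[-1,1]$ we write
\[
\zeta=\eta-y,\qquad \bar g=\int_0^1g(y+\theta\zeta)\,d\theta,\qquad\text{so that}\qquad \bar J=\frac{X(\eta)-X(y)}{\eta-y}.
\]
Functions without an argument or a bar are evaluated at $y$. The H\"older seminorm is $[\,\cdot\,]_\gamma$. All constants may depend on $\al$. The problem is invariant under the reflection $X(y)\mapsto-X(-y)$.

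\subsection{Bounds for the kernel}
Put $d_y=1-|y|$ and
\[
d\nu_y(\zeta)=\frac{\mu(y+\zeta)}{|\zeta|^{1+\al}}\,d\zeta,\qquad \Phi(y,r)=\frac{(d_y+r)^{\al/2}}{r^\al}\ge r^{-\al/2}.
\]
For $0<r\le1$ we have
\begin{gather}
\Big|\pv\int_{|\zeta|<r}\zeta\,d\nu_y\Big|\le Cr^{1-\al/2}\le Cr\,\Phi(y,r),\label{eq:m1}\\
\int_{|\zeta|<r}\Big(\frac\zeta r\Big)^2d\nu_y+\int_{|\zeta|\ge r}\Big(\frac{|\zeta|}r\Big)^{\al/4}d\nu_y\le C\,\Phi(y,r).\label{eq:m2}
\end{gather}
Indeed, \eqref{eq:m1} follows from $\mu\in C^{\al/2}(\RR)$, and \eqref{eq:m2} follows from
\[
\mu(y+\zeta)\le C(d_y+r)^{\al/2}\max\{1,|\zeta|/r\}^{\al/2}.
\]
In the other direction,
\begin{equation}\label{eq:m3}
\mu(y+\zeta)\ge c\,(d_y+|\zeta|)^{\al/2}\qquad\text{if } y\ge-\tfrac14\text{ and }-\tfrac12\le\zeta\le0,
\end{equation}
because then $1-y-\zeta\ge d_y+|\zeta|$ and $1+y+\zeta\ge\frac14$.

\subsection{Equations for the derivatives}
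For $F\in C^\infty[-1,1]$ the function $\Psi*(F\mu)$ is smooth in $(-1,1)$. We denote its $j$th derivative at $y$ by $\langle F\rangle_j$. If $F=F(y,\eta)$, the parameter $y$ is frozen in this operation, so that
\begin{equation}\label{eq:chain}
\partial_y\langle F\rangle_j=\langle F\rangle_{j+1}+\langle\partial_yF\rangle_j .
\end{equation}
By \eqref{eq:getoor}, $\langle1\rangle_0=y$, $\langle1\rangle_1=1$, and $\langle1\rangle_j=0$ for $j\ge2$. The distribution $\Psi$ is homogeneous of degree $-\al$, so $z\Psi^{(j)}=-(\al+j-1)\Psi^{(j-1)}$. Hence
\begin{equation}\label{eq:euler}
\langle\zeta F\rangle_j=(\al+j-1)\langle F\rangle_{j-1},\qquad j\ge1 .
\end{equation}

Expand $F=\sum_{i<j}F_i\zeta^i+\zeta^jF^\sharp$ about $\eta=y$, and apply \eqref{eq:euler} repeatedly. With $c_1=1$ and $c_j=(\al+1)\cdots(\al+j-1)$ we obtain $\langle F\rangle_j=c_jF_{j-1}+\al c_j\langle F^\sharp\rangle_0$. Since $\al\Psi(-\zeta)=-\zeta|\zeta|^{-1-\al}$, this says that
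\begin{equation}\label{eq:formula}
\langle F\rangle_j=c_j\Big\{F_{j-1}-\pv\int\zeta^{1-j}\Big(F-\sum_{i<j}F_i\zeta^i\Big)d\nu_y\Big\},\qquad j\ge1 .
\end{equation}
Moreover
\[
\langle F\rangle_0=yF(y,y)+\int\Psi(-\zeta)\big(F(y,\eta)-F(y,y)\big)\mu(\eta)\,d\eta
\]
is continuous for $y\in[-1,1]$. Therefore each $\langle F\rangle_j$ extends continuously to $y=\pm1$, where \eqref{eq:formula} holds with a convergent integral. By \eqref{eq:chain}, $F\mapsto\langle F\rangle_0$ maps $C^\infty([-1,1]^2)$ continuously into $C^\infty[-1,1]$.

In this notation $\NN[X]=\langle\bar J^{-\al}\rangle_0$. We claim that the Eulerian derivatives of the velocity are
\begin{equation}\label{eq:uj}
u_j:=(J^{-1}\partial_y)^j\NN[X]=\langle\bar J^{-\al-j}\rangle_j .
\end{equation}
Indeed, $\zeta\,\partial_y\bar J=\bar J-J$, so \eqref{eq:chain} and \eqref{eq:euler} give
\[
\partial_y\langle\bar J^{-\al-j}\rangle_j=\langle\bar J^{-\al-j}\rangle_{j+1}-\langle\bar J^{-\al-j-1}(\bar J-J)\rangle_{j+1}=J\,\langle\bar J^{-\al-j-1}\rangle_{j+1}.
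\]
For $j=1$, formulas \eqref{eq:formula} and \eqref{eq:uj} yield
\begin{equation}\label{eq:slope}
\partial_y\NN[X]=Ju_1=J^{-\al}+J\;\pv\int\big(J^{-1-\al}-\bar J^{-1-\al}\big)d\nu_y .
\end{equation}

\subsection{A regularized equation}
We construct solutions from
\begin{equation}\label{eq:reg}
\partial_tX=\NN[X]+\eps\cA X,\qquad \cA=(1-y^2)\partial_y^2-2y\partial_y+2 .
\end{equation}
The operator $\cA$ satisfies
\begin{equation}\label{eq:commute}
\partial_y^k\cA=\big(\Delta_k+2-k(k+1)\big)\partial_y^k,\qquad \Delta_k=(1-y^2)\partial_y^2-2(k+1)y\partial_y .
\end{equation}
We have $\Delta_kg\le0$ at every maximum point of $g$ in $[-1,1]$, including the endpoints.

\subsection{Bounds for Taylor expansions}\label{sec:taylor}
Fix $k\ge2$ and $0<\gamma\le\al/8$, and assume that
\[
B^{-1}\le J\le B,\qquad [J]_\gamma\le H .
\]
Let $Z=\partial_y^kX$, and let $y$ be a point where $|Z(y)|=\|Z\|_{L^\infty}=:G>0$. Define $r$ and $\delta$ by
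\begin{equation}\label{eq:r}
G=Hr^{\gamma+1-k},\qquad\delta=Hr^\gamma,\qquad\text{so that}\qquad G=\delta r^{1-k}.
\end{equation}
We assume that $r,\delta\le c_0$, where $c_0=c_0(\al,k,B)$ is small. Constants in this setting depend only on $\al$, $k$ and $B$.

On an interval of length $r$ containing $y$ we have $|J-J(y)|\le\delta$ and $|J^{(k-1)}|\le\delta r^{1-k}$. Interpolation on that interval, and the H\"older bound, give
\begin{equation}\label{eq:interp}
|J^{(i)}(y)|\le C\delta r^{-i}\quad(1\le i\le k-1),\qquad|\bar J-J|\le\delta\,(|\zeta|/r)^\gamma .
\end{equation}
Taylor's formula reads
\begin{equation}\label{eq:taylor}
\bar J-J=p(\zeta)+\frac{\zeta^{k-1}}{k!}E(\zeta),\qquad p(\zeta)=\sum_{i=1}^{k-1}\frac{J^{(i)}(y)}{(i+1)!}\zeta^i,
\end{equation}
where
\[
E(\zeta)=k\int_0^1(1-\theta)^{k-1}\big(Z(y+\theta\zeta)-Z(y)\big)d\theta .
\]
By the choice of $y$, the remainder $E$ has the sign of $-Z(y)$. The dissipation is
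\[
\DD=\int|E|\,d\nu_y=-\sgn Z(y)\int E\,d\nu_y .
\]
It is finite: if $|y|<1$ then $E=O(\zeta^2)$, and if $|y|=1$ then $E=O(\zeta)$ and $\mu(y+\zeta)=O(|\zeta|^{\al/2})$.

\section{Nonlinear lower bounds}
The first bound concerns derivatives of $X$, and the second concerns increments of the slope.

\begin{lemma}\label{lem:lower}
In the setting of Section \ref{sec:taylor}, $\DD\ge c\,G\,\Phi(y,r)$.
\end{lemma}

\begin{lemma}\label{lem:increment}
Let $B^{-1}\le J\le B$. There are $\gamma\in(0,\al/8]$ and $c>0$, depending only on $\al$ and $B$, with the following property. Suppose that $r=|y_1-y_2|\le\frac1{10}$ and $\lambda:=J(y_1)-J(y_2)=[J]_\gamma\,r^\gamma>0$. Then
\[
\partial_y\NN[X](y_1)-\partial_y\NN[X](y_2)\le-c\lambda r^{-\al/2},\qquad\Delta_1J(y_1)-\Delta_1J(y_2)\le0 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:lower}]
By \eqref{eq:taylor},
\[
Z(y)+E(\zeta)=k!\,\zeta^{1-k}\Big(\bar J-J-\sum_{i=1}^{k-2}\frac{J^{(i)}(y)}{(i+1)!}\zeta^i\Big).
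\]
For $|\zeta|\ge r$, \eqref{eq:interp} bounds the right side by $CG(r/|\zeta|)^{1/2}$. Hence there is $K=K(\al,k,B)\ge1$ such that $|E|\ge G/2$ for $|\zeta|\ge Kr$. By reflection we may assume $y\ge0$. If $c_0\le1/(4K)$, then \eqref{eq:m3} gives $\nu_y([-2Kr,-Kr])\ge c\,\Phi(y,r)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:increment}]
The constants in this proof do not depend on $\gamma$. By reflection we may assume $y_*:=\min\{y_1,y_2\}\ge-\frac14$. Write $\Phi=\Phi(y_1,r)$, which is comparable to $\Phi(y_2,r)$. Set
\[
b(x)=\lambda\big((|x|/r)^\gamma-1\big),\qquad b_1(\eta)=b(\eta-y_2),\qquad b_2(\eta)=b(\eta-y_1).
\]
Let $\sigma_1=1$ and $\sigma_2=-1$. The hypothesis on $\lambda$ implies that
\[
g_i(\eta):=b_i(\eta)-\sigma_i\big(J(\eta)-J(y_i)\big)\ge0,\qquad g_i(y_i)=b_i(y_i)=0 .
\]
Thus $\sigma_iJ-b_i$ is maximal at $y_i$. Since $b''<0$ away from the origin,
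\[
\sum_i\sigma_i\Delta_1J(y_i)\le\sum_i\Delta_1b_i(y_i)\le-4(y_1-y_2)\,b'(y_1-y_2)\le0 .
\]
This is the second assertion.

For the first assertion we use \eqref{eq:slope}. The local term is favorable, since $J(y_1)^{-\al}<J(y_2)^{-\al}$. At the base point $y=y_i$ write
\[
J\big(J^{-1-\al}-\bar J^{-1-\al}\big)=a(\zeta)(\bar J-J),\qquad c\le a\le C,\qquad|a(\zeta)-a(0)|\le C|\bar J-J| .
\]
Because $\sigma_i(\bar J-J)=\bar b_i-\bar g_i$, it remains to bound $S_1+S_2$, where
\[
S_i=\pv\int a\,(\bar b_i-\bar g_i)\,d\nu_{y_i}.
\]

For $|\zeta|<r/2$ we have $|b_i'|\le C\gamma\lambda/r$, $|b_i''|\le C\gamma\lambda/r^2$, and $|\bar b_i|\le C\gamma\lambda|\zeta|/r\le C\gamma$. Therefore
\[
a\bar b_i\le a(0)\bar b_i+C\bar b_i^{\,2}+C\gamma\bar g_i\le\tfrac12a(0)\,b_i'(y_i)\,\zeta+C\gamma\lambda\,(\zeta/r)^2+C\gamma\bar g_i .
\]
For $|\zeta|\ge r/2$, using $\gamma\le\al/8$,
\[
a\bar b_i\le C\lambda\big((1+|\zeta|/r)^\gamma-1\big)\le C\gamma\lambda\,(|\zeta|/r)^{\al/4}.
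\]
If $\gamma$ is small, the term $C\gamma\bar g_i$ is absorbed by $a\bar g_i$. Then \eqref{eq:m1} and \eqref{eq:m2} give
\[
S_i\le C\gamma\lambda\Phi-c\int\bar g_i\,d\nu_{y_i}.
\]

Let $I=[y_*-2r,y_*-r]$. On $I$ both $b_i$ are nonnegative, so $g_1+g_2=b_1+b_2+\lambda\ge\lambda$. For $\eta\in[y_*-3r,y_*-2r]$, the segment from $\eta$ to $y_i$ contains $I$ and has length at most $4r$. Hence $\bar g_i\ge(4r)^{-1}\int_Ig_i$. By \eqref{eq:m3}, these $\eta$ carry $\nu_{y_i}$-measure at least $c\Phi$. Adding the two estimates,
\[
S_1+S_2\le(C\gamma-c)\,\lambda\Phi .
\]
We fix $\gamma$ small and recall that $\Phi\ge r^{-\al/2}$.
\end{proof}

\section{Bounds for the nonlinear terms}\label{sec:nonlinear}
We work in the setting of Section \ref{sec:taylor}, at the point $y$. For $1\le j\le k$ define
\[
q_1(w)=(J+w)^{-\al-j}-J^{-\al-j},\qquad q_2(w)=q_1(w)+(\al+j)J^{-\al-j-1}w .
\]
Thus $q_m$ vanishes to order $m$ at $w=0$.

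\begin{lemma}\label{lem:terms}
For $m=1,2$ and $1\le j\le k$,
\[
\big|\langle q_m(\bar J-J)\rangle_j\big|\le C\delta^{m-1}r^{k-j}\,\DD .
\]
\end{lemma}

\begin{lemma}\label{lem:main}
If $c_0$ is small enough, then
\[
\sgn Z(y)\;\partial_y^k\NN[X](y)\le-c\,G\,r^{-\al/2}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:terms}]
Let $F=q_m(\bar J-J)$ and $\tilde F=q_m(p(\zeta))$. By \eqref{eq:interp}, $|p|\le C\delta\le1/(2B)$ on the complex disc $|\zeta|\le2r$. So $\tilde F$ is holomorphic there and $|\tilde F|\le C\delta^m$. In particular, its Taylor coefficients obey $|\tilde F_i|\le C\delta^mr^{-i}$. By \eqref{eq:taylor},
\[
|F-\tilde F|\le C\delta^{m-1}|\zeta|^{k-1}|E|\qquad\text{for }|\zeta|<r .
\]
Since $E=O(\zeta)$, it follows that $F_i=\tilde F_i$ for $i\le k-1$.

We now estimate the integrand in \eqref{eq:formula}. For $|\zeta|<r$,
\[
\Big|\zeta^{1-j}\Big(F-\sum_{i<j}F_i\zeta^i\Big)-\tilde F_j\zeta\Big|\le C\delta^mr^{1-j}(\zeta/r)^2+C\delta^{m-1}r^{k-j}|E| .
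\]
For $|\zeta|\ge r$ we have $|F|\le C\delta^m(|\zeta|/r)^{m\gamma}$ and $m\gamma\le\al/4$, so
\[
\Big|\zeta^{1-j}\Big(F-\sum_{i<j}F_i\zeta^i\Big)\Big|\le C\delta^mr^{1-j}(|\zeta|/r)^{\al/4}.
\]
Finally, $|F_{j-1}|\le C\delta^mr^{1-j}$ and $\Phi(y,r)\ge1$. Thus \eqref{eq:m1} and \eqref{eq:m2} give
\[
|\langle F\rangle_j|\le C\delta^mr^{1-j}\Phi(y,r)+C\delta^{m-1}r^{k-j}\DD .
\]
The first term equals $C\delta^{m-1}r^{k-j}G\,\Phi(y,r)$, and Lemma \ref{lem:lower} bounds it by a multiple of the second.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main}]
By \eqref{eq:uj} and the chain rule,
\[
\partial_y^k\NN[X]=J^ku_k+\sum_{j=1}^{k-1}P_j\,u_j,\qquad P_1=Z .
\]
Here $P_j$ is a polynomial in $J$ and its derivatives, and each of its monomials contains $k-j\ge1$ derivatives in total. By \eqref{eq:interp}, $|P_j|\le C\delta r^{j-k}$. Lemma \ref{lem:terms} with $m=1$ gives
\[
u_j=J^{-\al-j}\langle1\rangle_j+O(r^{k-j}\DD).
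\]
Since $\langle1\rangle_j=0$ for $j\ge2$, the sum over $j<k$ is $O(G+\delta\DD)$.

For $j=k$, Lemma \ref{lem:terms} with $m=2$ gives
\[
u_k=-(\al+k)J^{-\al-k-1}\langle\bar J-J\rangle_k+O(\delta\DD).
\]
By \eqref{eq:formula} and \eqref{eq:taylor},
\[
\langle\bar J-J\rangle_k=\frac{c_k}{k!}\Big(Z(y)-\int E\,d\nu_y\Big)=\frac{c_k}{k!}\,(G+\DD)\sgn Z(y).
\]
Altogether,
\[
\sgn Z(y)\,\partial_y^k\NN[X](y)\le-c\DD+C\delta\DD+CG .
\]
Lemma \ref{lem:lower} gives $\DD\ge cGr^{-\al/2}$, so the last two terms are absorbed when $\delta$ and $r$ are small.
\end{proof}

\section{Proof of Theorem \ref{thm:slope}, Regularity for Finite Slope}
In the first three steps, $X$ is a smooth solution of \eqref{eq:reg} with $J>0$ and $0\le\eps\le1$. It is defined on a time interval contained in $[0,1]$, and $B^{-1}\le J_0\le B$. No constant depends on $\eps$. Maxima in $y$ are Lipschitz functions of $t$. At almost every $t$, their derivative is obtained by differentiating at a maximum point.

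\subsection{Evolution of the maximal and minimal slope}
By \eqref{eq:commute}, $\partial_tJ=\partial_y\NN[X]+\eps\Delta_1J$. At a maximum of $J$ we have $\bar J\le J$, so \eqref{eq:slope} gives $\partial_tJ\le J^{-\al}$. At a minimum the inequality is reversed. Hence
\begin{equation}\label{eq:maxprinciple}
(\min J_0)^{1+\al}+(1+\al)t\le J^{1+\al}\le(\max J_0)^{1+\al}+(1+\al)t .
\end{equation}
In particular $\osc J(t)\le\omega:=\osc J_0$, and $B^{-1}\le J\le B+2$. We may assume $\omega>0$, since otherwise $X$ stays affine.

\subsection{Continuity of the slope}
Let $\gamma$ be given by Lemma \ref{lem:increment}, applied with $B+2$. We claim that, for $\tau\in\{0,1\}$,
\begin{equation}\label{eq:holder}
(t+\tau)\,[J(t)]_\gamma\le C\omega+\tau[J_0]_\gamma .
\end{equation}
On a compact time interval starting at $0$, let
\[
(t+\tau)\,\frac{J(y_1,t)-J(y_2,t)}{|y_1-y_2|^{\gamma}}
\]
attain its maximum at $(y_1,y_2,t)$. Define $r$ and $\lambda$ as in Lemma \ref{lem:increment}. If $t=0$ or $r>\frac1{10}$, then \eqref{eq:holder} is immediate. Otherwise the time derivative at the maximum is nonnegative, and the lemma gives
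\[
0\le\lambda-c(t+\tau)\lambda r^{-\al/2}.
\]
Thus $t+\tau\le Cr^{\al/2}$. The maximum is then at most $C\lambda r^{\al/2-\gamma}\le C\omega$, as claimed.

\subsection{Evolution of the higher derivatives}
Let $k\ge2$ and $G(t)=\|\partial_y^kX(t)\|_{L^\infty}$. Suppose that $[J(t)]_\gamma\le H$ for $t\ge t_0$. The numbers $r,\delta$ in \eqref{eq:r} are at most $c_0$ as soon as $G\ge C_1H$. Here $C_1$ depends on $\al$, $k$, $B$ and an upper bound for $H$. By \eqref{eq:commute}, the regularizing term has a favorable sign at a maximum of $|\partial_y^kX|$. Lemma \ref{lem:main} therefore gives
\[
\frac{dG}{dt}\le-c\,G\,(G/H)^{\kappa}\quad\text{whenever }G\ge C_1H,\qquad\kappa=\frac{\al}{2(k-1-\gamma)} .
\]
Consequently
\begin{equation}\label{eq:G}
G(t)\le C_1H+\min\big\{G(t_0),\,CH(t-t_0)^{-1/\kappa}\big\}.
\end{equation}
With $\tau=1$ in \eqref{eq:holder} and $t_0=0$, this bounds every derivative of order $k\ge2$ in terms of the data. The equation then bounds $X$ itself. With $\tau=0$, $t_0=t/2$ and $H=C\omega/t$, we obtain \eqref{eq:smoothing}.

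\subsection{Smooth data}\label{sec:smooth}
Let $X_0$ be smooth with $J_0>0$. By Lemma \ref{lem:local} and the bounds above, \eqref{eq:reg} has a smooth solution on $[0,1]$ for each $\eps\in(0,1]$. These solutions are bounded in every $C^k$, uniformly in $\eps$, and so are their time derivatives. A subsequence converges, as $\eps\to0$, to a smooth solution of \eqref{eq:X}. Repeating the construction on successive unit time intervals gives a global smooth solution, which satisfies \eqref{eq:maxprinciple} for all $t\ge0$.

We check that this solution is the gradient flow. Fix a time, let $Y\in L^2(\mu)$ be nondecreasing, and put $V=Y-X$. Since $W$ is convex on each half-line and $W'=-\Psi$,
\[
W\big(Y(y)-Y(\eta)\big)\ge W\big(X(y)-X(\eta)\big)-\Psi\big(X(y)-X(\eta)\big)\big(V(y)-V(\eta)\big).
\]
Integrate against $\frac12\mu(y)\mu(\eta)$ over $|y-\eta|>\sigma$. By symmetry, the last term contributes $-\int V\NN_\sigma[X]\,\mu$, where $\NN_\sigma$ is the truncation of the integral in \eqref{eq:X}. By \eqref{eq:m1} and the smoothness of $\bar J$, we have $\NN_\sigma[X]\to\NN[X]$ uniformly as $\sigma\to0$. The other two integrals converge to $\EE[Y]$ and $\EE[X]$, because $W(z)\ge-C(1+|z|)$. Thus
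\[
\EE[Y]\ge\EE[X]-\int(Y-X)\,\NN[X]\,\mu\,dy .
\]
This means that $-\partial_tX\in\partial\EE[X]$, as required.

\subsection{Lipschitz data}
Let $X_0$ be Lipschitz. Approximate it uniformly by smooth maps $X_0^n$ whose slopes are positive and uniformly bounded. By contraction, $X^n(t)\to X(t)$ in $L^2(\mu)$. By \eqref{eq:maxprinciple}, the slopes of $X^n(t)$ lie between $R(t)$ and a locally bounded function of $t$, independent of $n$. We may therefore apply the estimates above starting from any positive time. They bound $X^n$ in every $C^k$, locally uniformly for $t>0$. Hence $X$ is regular on $(0,\infty)$.

If $B^{-1}\le X_0'\le B$, we choose the slopes of $X_0^n$ between the essential infimum and supremum of $X_0'$. Then \eqref{eq:smoothing} passes to the limit. \qed

\section{Proof of Theorem \ref{thm:AB}, the Aronson--B\'enilan Estimate}
By approximation and contraction in $L^2(\mu)$, it suffices to treat the smooth solutions of Section \ref{sec:smooth}. The first inequality follows from \eqref{eq:maxprinciple}, which gives $J\ge R(t)$.

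For the second, recall that $\partial_tJ=Ju_1$ and $u_1=\langle\bar J^{-1-\al}\rangle_1$. Therefore
\[
\partial_tu_1=-(1+\al)\big\langle\bar J^{-2-\al}\,\overline{Ju_1}\big\rangle_1 .
\]
Let $u_1(\cdot,t)$ attain its maximum $K$ at $y$. The function $F=\bar J^{-2-\al}\,\overline{J(K-u_1)}$ is nonnegative and vanishes at $\eta=y$. So \eqref{eq:formula} gives $\langle F\rangle_1=-\int F\,d\nu_y\le0$. Hence, at $y$,
\[
\partial_tu_1=-(1+\al)\big(K^2-\langle F\rangle_1\big)\le-(1+\al)K^2 .
\]
It follows that $u_1\le1/((1+\al)t)=\dot R/R$. Thus $J/R$ is nonincreasing in time, and we integrate this from $\eta$ to $y$. \qed

\section{Proof of Theorem \ref{thm:eventual}, Eventual Regularity}
Equation \eqref{eq:X} is invariant under $X\mapsto\lambda^{-1}X(y,\lambda^{1+\al}t)$, so we may take $L=1$. We first show that the slope becomes finite at a universal time.

\subsection{A two-point barrier}
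Let $\kappa_0=2/(2+\al)$, and let $c_*\in(0,\frac18]$ be a small constant, fixed below. Define $A$ and $h$ by
\[
\dot A=2A^{-\al},\quad A(0)=2,\qquad\dot h=-c_*A^{-1-\al}h^{\kappa_0},\quad h(0)=1 .
\]
Since $\kappa_0<1$ and $\int_0^\infty A^{-1-\al}dt=\infty$, the function $h$ reaches zero at a finite time $T=T(\al)$.

Let $X$ be a smooth solution with $\osc X_0<2$. We claim that
\begin{equation}\label{eq:barrier}
X(y,t)-X(\eta,t)<A(t)\big(h(t)+y-\eta\big)\qquad\text{for }y\ge\eta,\ 0\le t<T .
\end{equation}
This holds at $t=0$. Suppose that equality first occurs at a time $t<T$ and a pair $(y,\eta)$. Then $\ell=y-\eta>0$, and at this time
\begin{equation}\label{eq:touch}
\NN[X](y)-\NN[X](\eta)\ge\dot A(h+\ell)+A\dot h=A^{-\al}\big(2h+2\ell-c_*h^{\kappa_0}\big).
\end{equation}
On the other hand, \eqref{eq:getoor} gives
\[
\NN[X](y)-\NN[X](\eta)=A^{-\al}\ell+\pv\int\Gamma(z)\mu(z)\,dz,
\]
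where
\[
\Gamma(z)=\Psi\big(X(y)-X(z)\big)-\Psi\big(X(\eta)-X(z)\big)-\Psi\big(A(y-z)\big)+\Psi\big(A(\eta-z)\big).
\]
We show that $\Gamma\le0$. In each case we subtract the equality at $(y,\eta)$ from the non-strict form of \eqref{eq:barrier} at another pair.

If $\eta<z<y$, the pairs $(z,\eta)$ and $(y,z)$ give
\[
X(y)-X(z)\ge A(y-z),\qquad X(z)-X(\eta)\ge A(z-\eta).
\]
Since $\Psi$ is odd and decreasing on $(0,\infty)$, we get $\Gamma(z)\le0$.

If $z<\eta$, the pair $(y,z)$ gives $0<v:=X(\eta)-X(z)\le A(\eta-z)$. The first two terms of $\Gamma$ equal $\Psi(v+A\ell+Ah)-\Psi(v)$. This is increasing in $v$, because $\Psi$ is convex on $(0,\infty)$. Hence
\begin{equation}\label{eq:gain}
\Gamma(z)\le-A^{-\al}\big(\Psi(y-z)-\Psi(y-z+h)\big)\le-A^{-\al}\frac{h}{(y-z+h)^{1+\al}} .
\end{equation}
The case $z>y$ is symmetric.

Comparing with \eqref{eq:touch}, we find that
\begin{equation}\label{eq:contra}
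2h+\ell+A^\al\int|\Gamma|\,\mu\,dz\le c_*h^{\kappa_0}.
\end{equation}
Set $\sigma=h^{\kappa_0}/8$, so that $h\le8\sigma$. By \eqref{eq:contra}, $\ell<\sigma\le\frac18$, and after a reflection we may assume $\eta\ge-\frac14$. For $z\in[\eta-2\sigma,\eta-\sigma]$ we have $y-z+h\le11\sigma$, and $\mu(z)\ge c\sigma^{\al/2}$ by \eqref{eq:m3}. Thus \eqref{eq:gain} gives
\[
A^\al\int|\Gamma|\,\mu\,dz\ge c\,h\,\sigma^{-\al/2}\ge c\,h^{1-\al\kappa_0/2}=c\,h^{\kappa_0},
\]
with $c$ depending only on $\al$. If $c_*<c$, this contradicts \eqref{eq:contra}. The claim follows.

\subsection{Regularity and convergence}
Letting $t\to T$ in \eqref{eq:barrier} gives $J(\cdot,T)\le A(T)$. Together with \eqref{eq:maxprinciple}, this yields
\begin{equation}\label{eq:twosided}
(1+\al)t\le J(y,t)^{1+\al}\le(1+\al)t+A(T)^{1+\al},\qquad t\ge T .
\end{equation}
Now let $\rho_0$ be as in the theorem, so that $\osc X_0\le1$. Approximate $X_0$ in $L^2(\mu)$ by smooth maps with positive slope and oscillation less than $2$. The bounds \eqref{eq:twosided} pass to the limit. In particular $X(T)$ is Lipschitz, and Theorem \ref{thm:slope} proves (i) with $C_\al=T(\al)$.

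For $k=0$, part (ii) follows from \eqref{eq:twosided}. For $k\ge1$, fix $t\ge2T$, let $\lambda^{1+\al}=t/2$, and consider the solution
\[
Y(y,\tau)=\lambda^{-1}X\big(y,\lambda^{1+\al}(1+\tau)\big).
\]
By \eqref{eq:twosided}, the slope of $Y(\cdot,0)$ lies between two positive constants depending only on $\al$, and its oscillation is at most $C/t$. Estimate \eqref{eq:smoothing} at $\tau=1$ gives
\[
\|\partial_y^{k+1}X(t)\|_{L^\infty}\le C_{\al,k}\,\lambda/t .
\]
Since $R(t)/\lambda$ depends only on $\al$, this proves (ii). \qed

\appendix
\section{Local Existence for the Regularized Equation}

\begin{lemma}\label{lem:local}
Let $0<\eps\le1$, and let $X_0\in C^\infty[-1,1]$ with $J_0>0$. Then \eqref{eq:reg} has a smooth solution with $J>0$ on an interval $[0,T_0]$, where $T_0$ depends only on $\al$, $\eps$, $\min J_0$ and $\|X_0\|_{C^3}$.
\end{lemma}

\begin{proof}
Fix $\beta\in(\max\{1,\al\},2)$ and define
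\[
\|g\|_*=\sup|g|+\sup_yd_y^{1-\beta/2}|g'(y)|+\sup_{0<|\zeta|\le d_y/2}d_y^{\beta/2}\,\frac{|g'(y+\zeta)-g'(y)|}{|\zeta|^{\beta-1}} .
\]
Set also $\|X\|_{k,*}=\sup|X|+\sum_{i=1}^k\|\partial_y^iX\|_*$.

\emph{The nonlinearity.} The norm $\|\cdot\|_*$ is an algebra norm up to a constant, and negative powers are locally Lipschitz on positive functions. The norm does not increase under $g\mapsto g(y+\theta(\cdot-y))$ for $0\le\theta\le1$, since $d_{y+\theta(\eta-y)}\ge\theta d_\eta$. Moreover
\begin{equation}\label{eq:Lstar}
\Big|\pv\int\big(g(y)-g(y+\zeta)\big)d\nu_y\Big|\le C\|g\|_* .
\end{equation}
To see this, on $|\zeta|\le d_y/2$ expand to first order and use \eqref{eq:m1}. That part is at most $Cd_y^{(\beta-\al)/2}\|g\|_*$. On the complement, use $|g(y+\zeta)-g(y)|\le C|\zeta|^{\beta/2}\|g\|_*$ and $\mu(y+\zeta)\le C|\zeta|^{\al/2}$.

Up to the factor $1/\al$, $\NN[X]$ is the integral in \eqref{eq:Lstar} with $g=\zeta\bar J^{-\al}$. By \eqref{eq:formula} and \eqref{eq:uj},
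\[
u_j=c_j\Big\{Q(y)+\pv\int\big(Q(y)-Q(y+\zeta)\big)d\nu_y\Big\}.
\]
Here $Q(\eta)$ is $\bar J^{-\al-1}$ if $j=1$. If $j\ge2$, it is a weighted average of $\partial_\eta^{j-1}\bar J^{-\al-j}$ over the segment from $y$ to $\eta$. Also,
\[
\partial_\eta^i\bar J=\int_0^1\theta^iJ^{(i)}(y+\theta\zeta)\,d\theta .
\]
Consequently, on smooth maps with slope bounded below and $\|\cdot\|_{1,*}$ bounded,
\begin{equation}\label{eq:lip}
\|\NN[X]\|_{C^1}\le C,\qquad\|\NN[X]-\NN[Y]\|_{C^1}\le C\|X-Y\|_{1,*}.
\end{equation}
For $k\ge2$, the derivative $\partial_y^kX$ enters $\partial_y^k\NN[X]$ linearly. Hence
\begin{equation}\label{eq:tame}
\|\NN[X]\|_{C^k}\le C\big(\|X\|_{k-1,*},\min J\big)\,\big(1+\|X\|_{k,*}\big).
\end{equation}

\emph{The linear part.} The operator $\Delta_k$ is the Laplacian of the sphere $S^{2k+2}$ acting on zonal functions. For $t\le1$ and $\|g\|_{L^\infty}\le1$, the standard heat kernel bounds on the sphere show that $v=e^{t\Delta_k}g$ has gradient $O(t^{-1/2})$ and Hessian $O(t^{-1})$. The gradient has length $\sqrt{1-y^2}\,|v'|$. The Hessian has eigenvalues $(1-y^2)v''-yv'$ and $-yv'$. Thus
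\[
|v|\le1,\qquad d_y^{1/2}|v'|\le Ct^{-1/2},\qquad|v'|+d_y|v''|\le Ct^{-1}.
\]
Interpolating these bounds gives $\|v\|_*\le Ct^{-\beta/2}$. By \eqref{eq:commute}, first on polynomials and then by density, $e^{t\cA}$ is a continuous semigroup on every $C^k$. It does not decrease the minimal slope, and
\[
\|e^{t\cA}X\|_{k,*}\le C_kt^{-\beta/2}\|X\|_{C^k}\qquad(t\le1).
\]

\emph{The iteration.} Starting from $X^0=X_0$, define the smooth functions
\[
X^{n+1}(t)=e^{\eps t\cA}X_0+\int_0^te^{\eps(t-\tau)\cA}\NN[X^n(\tau)]\,d\tau .
\]
We have $\|e^{\eps t\cA}X_0\|_{1,*}\le C\|X_0\|_{C^3}$ and $\beta/2<1$. By \eqref{eq:lip}, there is therefore a time $T_0$, with the stated dependence, such that the iterates are bounded and Cauchy in $\sup_{[0,T_0]}\|\cdot\|_{1,*}$. Their slopes remain at least $\frac12\min J_0$.

Suppose that the iterates are bounded in $\|\cdot\|_{k-1,*}$ on $[0,T_0]$. For $M$ large, \eqref{eq:tame} gives
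\[
\sup_te^{-Mt}\|X^{n+1}\|_{k,*}\le C+\tfrac12\sup_te^{-Mt}\|X^n\|_{k,*}.
\]
By induction on $k$, the iterates are bounded in every $C^k$ on the same interval $[0,T_0]$. They therefore converge in every $C^k$, and the limit is a smooth solution.
\end{proof}

\end{document}
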